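# The monotonicity method in impedance tomography without a definiteness assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harrach and Ullrich showed that monotonicity tests recover the outer shape of an inclusion if the conductivity contrast is locally of one sign at its outer boundary. We remove this assumption. In the plane the tests are exact for all bounded measurable conductivities and backgrounds. In dimensions $n\ge3$ they are exact for piecewise Lipschitz conductivities in a Lipschitz background. Measurements may be confined to any open boundary patch. The special case of an empty test set gives uniqueness in Calderón's problem with local data, for $L^\infty$ conductivities when $n=2$ and for Lipschitz conductivities when $n\ge3$.

## 1. Results

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. Conductivities are real scalars in $L^\infty_+$, that is, bounded above and below by positive constants. For a mean-free current $g\in L^2_\diamond(\Gamma)$, let $u^g_\sigma$ solve $\nabla\cdot\sigma\nabla u=0$ with Neumann data $g$ on $\Gamma$ and $0$ elsewhere. The local Neumann-to-Dirichlet map is $\Lambda(\sigma)g=u^g_\sigma|_\Gamma$. Its derivative satisfies $\langle g,(\Lambda'(\sigma)\kappa)g\rangle=-\int_\Omega\kappa|\nabla u^g_\sigma|^2$.

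Call $U\subset\overline\Omega$ *accessible* if it is relatively open, it meets $\Gamma$, and $U\cap\Omega$ is connected. The *outer support* $\operatorname{out}\kappa$ is the complement in $\overline\Omega$ of the union of the accessible sets on which $\kappa=0$ a.e. A *test set* is a set $\mathcal C$ with $\mathcal C=\operatorname{out}\chi_{\mathcal C}$.

Let $\sigma_0$ be the known background and $\sigma$ the unknown conductivity. Put $\kappa=\sigma-\sigma_0$, extended by zero to $\mathbb R^n$, and $D=\operatorname{out}\kappa$. The monotonicity test and its linearization ask whether, for some $\alpha>0$,

$$\Lambda\big((1+\alpha\chi_{\mathcal C})\sigma_0\big)\le\Lambda(\sigma)\le\Lambda\big((1+\alpha\chi_{\mathcal C})^{-1}\sigma_0\big),\tag{T}$$

$$\Lambda(\sigma_0)+\alpha\Lambda'(\sigma_0)\chi_{\mathcal C}\le\Lambda(\sigma)\le\Lambda(\sigma_0)-\alpha\Lambda'(\sigma_0)\chi_{\mathcal C}.\tag{L}$$

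### Previous results

Harrach and Ullrich [HU, Theorems 4.7 and 4.9] proved that such tests characterize $D\subset\mathcal C$ in two cases. Either $\sigma$ is piecewise analytic, or $\kappa^+$ and $\kappa^-$ have disjoint supports and a mild support condition holds. They remarked that they knew no natural larger class with the local definiteness property that their proof needs.

Later work treats irregular inclusions [GS], extreme and degenerate inclusions [CDGH, GH], and anisotropic and complex coefficients [GJZ1, GJZ2]. All these results assume definiteness at the outer boundary. In [GJZ1, §3], for example, every neighbourhood of every point of $\partial D$ must contain a relatively open piece of $D$ that reaches $\partial D$ and on which $\kappa$ has one sign. This excludes even the smooth contrast $\frac12e^{-1/t}\sin(1/t)$ with $t=(r^2-|x|^2)_+$.

For $\mathcal C=\emptyset$ the question is Calderón's uniqueness problem with local data.

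- For $n=2$, uniqueness is known for $L^\infty$ conductivities from full data [AP], or from the local Dirichlet-to-Neumann and Neumann-to-Dirichlet maps together [ALP]. From one local map it is known for sufficiently smooth conductivities [IUY].
- For $n\ge3$, full data determine Lipschitz conductivities [CR] and some rougher ones [CJLT2, A1]. Uniqueness from an arbitrary patch was recently proved for $C^\infty$ conductivities [O1].

### New results

Call a point *regular* if it has a neighbourhood in which either

- $\kappa\ge0$ a.e. or $\kappa\le0$ a.e., or
- $\kappa$ is Lipschitz on each side of a Lipschitz graph through the point.

**Theorem 1.** Let $\sigma,\sigma_0\in L^\infty_+(\Omega)$. If $n=2$, assume nothing more. If $n\ge3$, assume that $\sigma_0$ is Lipschitz, and that all points of $\partial D\cap(\Omega\cup\Gamma)$ are regular outside a closed null set $\Sigma$ whose removal disconnects no domain. Then for every test set $\mathcal C$,

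$$D\subset\mathcal C\iff(\mathrm T)\iff(\mathrm L).$$

In particular, $D$ is the intersection of all test sets that pass either test.

Any closed $\Sigma$ with $\mathcal H^{n-1}(\Sigma)=0$ is allowed, such as the edges and corners of a partition. So for $n\ge3$ the theorem covers piecewise Lipschitz conductivities with no sign condition, as well as the case of disjoint supports. In the interior of $D$, $\sigma$ is arbitrary.

Some hypothesis is necessary for $n=3$, because distinct $L^\infty_+$ conductivities can have the same full data [O2]. We make no claim about anisotropic or extreme coefficients.

**Corollary 2.** The local Neumann-to-Dirichlet map on $\Gamma$ determines $\sigma$ within $L^\infty_+(\Omega)$ if $n=2$, and within the Lipschitz conductivities if $n\ge3$. The same holds for the local Dirichlet-to-Neumann map.

Both results follow from an interior theorem. Call weak solutions of $\nabla\cdot\gamma\nabla u=0$ *$\gamma$-harmonic*. A *Green kernel* for $\gamma$ on an open set $V$ is a symmetric continuous function $G(x,y)$, $x\ne y$, with two properties:

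- It is $\gamma$-harmonic in each variable.
- For each ball $B\Subset V$, its difference from the Dirichlet Green function of $B$ extends continuously to $B\times B$ and is $\gamma$-harmonic there in each variable.

No boundary condition is imposed.

**Theorem 3.** Let $V\subset\mathbb R^n$ be a domain and let $\gamma_1,\gamma_2\in L^\infty_+(V)$ be locally Lipschitz if $n\ge3$. Let $G_j$ be Green kernels for $\gamma_j$. If $\gamma_1=\gamma_2$ on a ball $E_0\subset V$ and $G_1=G_2$ on $E_0\times E_0$, then $\gamma_1=\gamma_2$ in $V$.

**Method and credit.** We continue a mixed Green kernel up to the diagonal and use it to transfer solutions. This strategy is due to [O1], for smooth metrics; see also [CJLT1] and, for local kernels, [A2]. Lemma 5 is a form of the classical common-basis method [Ze].

The new ingredients are:

- the conversion of the test inequality into an equality of Green kernels (§3);
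- a continuation along distance functions of negatively curved metrics that works for rough coefficients (§4);
- a zero-counting argument in the plane, in the spirit of the Gleason–Kahane–Żelazko theorem (§5);
- an ultrahyperbolic energy estimate, akin to the Pestov identity, that tolerates Lipschitz coefficients (§6).

## 2. Tools

In this section conductivities are as in Theorem 3. We write $\|\cdot\|_X$ for the $L^2(X)$ norm and use interior elliptic estimates freely.

### 2.1 Planar facts

Let $n=2$. On a simply connected domain, a $\gamma$-harmonic $u$ has a conjugate $v$ with $\bar\partial v=i\gamma\bar\partial u$. Equivalently [AP], $f=u+iv$ solves

$$\bar\partial f=\mu\,\overline{\partial f},\qquad\mu=\frac{1-\gamma}{1+\gamma}.$$

We call such $f$ *$\gamma$-holomorphic*. On compact subsets of a domain, $f$ is controlled by the $L^2$ norm of $u$ and the value of $v$ at one point.

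Fix a disc $B$ and $k_0<1$. The following facts hold for some $p>2$; see [AIM].

**(Q1)** If $|a|+|b|\le k_0\chi_B$ and $F\in L^p(B)$, then $\bar\partial w=a\partial w+b\overline{\partial w}+F$ has a unique solution with $\nabla w\in L^p(\mathbb C)$ and $w=O(1/z)$. It satisfies $\|w\|_\infty+\|\nabla w\|_p\le C\|F\|_p$. It is given by a Neumann series in the Beurling transform. Hence it depends continuously, in these norms, on $F\in L^p$ and on $a,b$ with respect to convergence in measure.

**(Q2)** Quasiregular maps, meaning $W^{1,2}_{\rm loc}$ solutions of $|\bar\partial f|\le k_0|\partial f|$, lie in $W^{1,p}_{\rm loc}$ and are closed under locally uniform limits. Nonconstant ones have $\partial f\ne0$ a.e., and their zeros are isolated and of positive index. A *principal map* is a quasiregular $h=z+O(1/z)$ on $\mathbb C$ that is holomorphic off $\overline B$. Principal maps are homeomorphisms and form a compact family. If $\bar\partial h=q\partial h$, every local solution of the same equation is a holomorphic function of $h$.

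**(Q3)** (Bers–Nirenberg.) Let a continuous $f\in W^{1,2}_{\rm loc}$ satisfy $|\bar\partial f|\le m|\partial f|+A|f|$ on an open set, where $0\le m\le k_0\chi_B$ and $A\in L^p(B)$. Then $f=e^sF\circ h$ with $F$ holomorphic, $h$ principal, $\|s\|_\infty\le C\|A\|_p$ and $\|h-\mathrm{id}\|_\infty\le C\|m\|_p$.

To obtain (Q3), write $\bar\partial f=q\partial f+bf$ with $|q|\le m$ and $|b|\le A$. Then solve $\bar\partial s=q\partial s+b$ and $\bar\partial h=q\partial h$ by (Q1).

**Lemma 4.** Let $\gamma\in L^\infty_+(B)$ and $\delta>0$. There is $C_\delta$ such that every $\gamma$-holomorphic $f$ on an open subset of $B$ satisfies

$$C_\delta^{-1}|F\circ h|\le|f|\le C_\delta|F\circ h|$$

for some holomorphic $F$ and some principal map $h$ with $\|h-\mathrm{id}\|_\infty\le\delta$.

*Proof.* Take a smooth $a$ with the same bounds as $\gamma$, and put $f_a=au+iv$. Then $|f_a|$ is comparable to $|f|$, and

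$$\bar\partial f_a=(a-\gamma)\bar\partial u+u\bar\partial a,\qquad\partial f_a=(a+\gamma)\partial u+u\partial a.$$

So $|\bar\partial f_a|\le\frac{|a-\gamma|}{a+\gamma}|\partial f_a|+C_a|f_a|$. Choose $\|a-\gamma\|_p$ small and apply (Q3). ∎

### 2.2 Propagation of smallness

For bounded open sets $X_+,X_*\subset X_-$, say that $(X_+,X_*,X_-)$ *has exponent $\theta$* if all $\gamma$-harmonic $u\in L^2(X_-)$ satisfy

$$\|u\|_{X_*}\le C\|u\|_{X_+}^\theta\|u\|_{X_-}^{1-\theta}.$$

**(P1)** If $X_-$ is connected, $X_+\ne\emptyset$ and $X_*\Subset X_-$, the triple has a positive exponent. In particular, unique continuation from open sets holds.

**(P2)** For fixed small $r$, concentric balls of radii $\varepsilon,2\varepsilon,r$ have an exponent that tends to $1$ as $\varepsilon\to0$, locally uniformly in the centre.

For Lipschitz coefficients these follow from the three-ball inequality [ARRV]. In the plane they follow from Lemma 4, Hadamard's three-circle theorem and chains of discs.

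### 2.3 Extension from a cross

A *joint solution* is a continuous function $K(x,y)$ on an open subset of $\mathbb R^{2n}$ that is $\gamma_1$-harmonic in $x$ and $\gamma_2$-harmonic in $y$. Arguing in one variable at a time shows that joint solutions are closed under $L^2_{\rm loc}$ limits and have unique continuation on connected sets.

**Lemma 5.** Let $(X_+,X_*,X_-)$ have exponent $\theta_1$ for $\gamma_1$, and let $(Y_+,Y_*,Y_-)$ have exponent $\theta_2$ for $\gamma_2$, with $\theta_1+\theta_2>1$. Let $K$ be a bounded joint solution on $(X_+\times Y_-)\cup(X_-\times Y_+)$. Then some joint solution on $X_*\times Y_*$ equals $K$ on $(X_*\cap X_+)\times(Y_*\cap Y_+)$.

*Proof.* Let $\mathcal H$ be the space of $\gamma_2$-harmonic functions in $L^2(Y_-)$, and let $R:\mathcal H\to L^2(Y_+)$ be restriction. For $j\ge0$ let $P_j$ be the spectral projection of $R^*R$ for $(4^{-j-1},4^{-j}]$. Put $A_j=(R^*R)^{-1}P_jR^*$, so that $\|A_j\|\le2^{j+1}$ and $A_jR=P_j$.

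The functions $K_j(x,\cdot)=A_j[K(x,\cdot)|_{Y_+}]$ are joint solutions on $X_-\times Y_-$, with

$$\|K_j\|_{X_-\times Y_-}\le C2^j,\qquad\|K_j\|_{X_+\times Y_-}\le C.$$

The inequality in $x$ and Hölder's inequality give $\|K_j\|_{X_*\times Y_-}\le C2^{j(1-\theta_1)}$. On the range of $P_j$ we have $\|b\|_{Y_+}\le2^{-j}\|b\|_{Y_-}$, hence $\|b\|_{Y_*}\le C2^{-j\theta_2}\|b\|_{Y_-}$. So $\sum K_j$ converges in $L^2(X_*\times Y_*)$. It agrees with $K$ where claimed, because $R\sum P_j=R$. ∎

## 3. Theorem 3 implies Theorem 1 and Corollary 2

We use the monotonicity inequality [HU, Lemma 3.1], valid for every $\tau\in L^\infty_+(\Omega)$:

$$\int_\Omega\frac{\sigma_0}{\tau}(\tau-\sigma_0)|\nabla u^g_{\sigma_0}|^2\le\langle g,(\Lambda(\sigma_0)-\Lambda(\tau))g\rangle\le\int_\Omega(\tau-\sigma_0)|\nabla u^g_{\sigma_0}|^2.\tag{1}$$

If $D\subset\mathcal C$, then (T) holds for large $\alpha$ because $\Lambda$ is monotone. Applying (1) to the two test conductivities shows that (T) implies (L). Also, $D$ is itself a test set. It remains to assume (L) and prove that $\kappa=0$ on each accessible $U$ disjoint from $\mathcal C$.

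**Step 1: matching Green kernels.** Write $\Lambda_1=\Lambda(\sigma)$, $\Lambda_2=\Lambda(\sigma_0)$ and $[g]=\|\nabla u^g_{\sigma_0}\|_{\mathcal C}$. Polarizing (L) gives

$$|\langle g,(\Lambda_1-\Lambda_2)g'\rangle|\le\alpha[g][g'].\tag{2}$$

By density, (1) and (2) hold for mean-free $H^{-1/2}$ currents with compact support in $\Gamma$.

Choose a ball $B'$ centred on $U\cap\Gamma$ with $\overline{B'}\cap\overline\Omega\subset U$ and $\overline{B'}\cap\partial\Omega\subset\Gamma$. Put $\widetilde\Omega=\Omega\cup B'$. Let $\gamma_2\in L^\infty_+(\widetilde\Omega)$ extend $\sigma_0$, Lipschitz if $n\ge3$, and put $\gamma_1=\gamma_2+\kappa$. In $B'\setminus\overline\Omega$ choose a closed ball $B''$ and a disjoint open ball $E_0$. The set

$$V=\big((U\cap\Omega)\cup B'\big)\setminus B''$$

is a domain disjoint from $\mathcal C$. The forms

$$a_j(u,v)=\int_{\widetilde\Omega}\gamma_j\nabla u\cdot\nabla v+\int_{B''}uv$$

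are coercive on $H^1(\widetilde\Omega)$. Let $N_j$ be their solution operators.

For $F\in L^2(E_0)$ let $u_j=N_jF$, and let $g_j$ be the Neumann data of $u_j|_\Omega$. These currents are mean-free and supported in $\overline{B'}\cap\partial\Omega$. Test both equations with $u_2-u_1$ and subtract. The contribution from outside $\Omega$ is nonnegative, so $e=g_2-g_1$ satisfies $\langle e,\Lambda_2g_2-\Lambda_1g_1\rangle\le0$. Therefore

$$[e]^2\le C\langle e,\Lambda_1e\rangle\le C\langle e,(\Lambda_1-\Lambda_2)g_2\rangle\le C\alpha[e][g_2],$$

and so $[g_1]\le C[g_2]$.

Define $R:L^2(\widetilde\Omega)\to L^2(\mathcal C)^n$ by $RF=\nabla N_2F|_{\mathcal C}$. For $F,F'\in L^2(E_0)$,

$$|\langle F',(N_2-N_1)F\rangle|=\Big|\int_\Omega\kappa\nabla u_1\cdot\nabla u_2'\Big|=|\langle g_1,(\Lambda_2-\Lambda_1)g_2'\rangle|\le C\|RF\|\,\|RF'\|.$$

Hence there is a bounded symmetric operator $S$ on $L^2(\mathcal C)^n$ with $\langle F',(N_1-N_2)F\rangle=\langle RF',SRF\rangle$ for all such $F,F'$.

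Let $G_1$ and $G_2$ be the kernels of $N_1$ and $N_2+R^*SR$. They agree on $E_0\times E_0$. Functions in the range of $R^*$ have their sources in $\mathcal C$, so they are $\gamma_2$-harmonic in $V$.

It follows that $G_j$ is a Green kernel for $\gamma_j$ on $V$. Indeed, suppose a bounded operator between the $L^2$ spaces of two balls and its adjoint both have $\gamma_j$-harmonic range. By interior Hölder estimates, its kernel is continuous and $\gamma_j$-harmonic in each variable. Apply this on pairs of disjoint balls, and on a single ball after subtracting the Dirichlet Green operator.

For $n=2$, Theorem 3 now gives $\kappa=0$ in $V$, which proves Theorem 1. Assume from here on that $n\ge3$.

**Step 2: regions of one sign.** Suppose that $\kappa$ has one sign on a domain $O$ with $E_0\subset O\subset V$. We show that $\kappa=0$ in $O$. This is the localized-potentials argument of [Ge, HU].

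By (1) and (L), every $u=N_2F$ with $F\in L^2(E_0)$ satisfies

$$\int_O|\kappa||\nabla u|^2\le C\int_{\Omega\setminus O}|\nabla u|^2.$$

Let $u_0$ be $\gamma_2$-harmonic near a closed ball $B\subset O\cap\Omega$. By the Riesz theorem there is $\Psi\in L^2(\Omega\setminus O)^n$ such that the functional

$$\ell(v)=\int(|\kappa|\chi_B\nabla u_0-\Psi)\cdot\nabla v$$

annihilates all these $u$. So $z=N_2\ell$ vanishes on $E_0$, and then on $O\setminus B$ by unique continuation. Testing its equation with a cutoff of $u_0$ gives $\int_B|\kappa||\nabla u_0|^2=0$. Near any point there is a solution $u_0$ with nonvanishing gradient, so $\kappa=0$ in $O$.

**Step 3: crossing interfaces.** Shrink $E_0$ so that it avoids $\Sigma$. Let $E$ be the component of $(V\setminus\Sigma)\setminus\operatorname{supp}\kappa$ containing $E_0$. The difference $G_1-G_2$ extends to a joint solution on $E\times E$, so it vanishes there.

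Suppose that $E$ has a boundary point $p$ in the domain $V\setminus\Sigma$. Then $p\in\operatorname{supp}\kappa\subset D$. Every point of $E\cap\Omega$ can be joined to $\Gamma$ within $E$, so it lies outside $D$. Thus $p\in\partial D\cap(\Omega\cup\Gamma)$, and $p$ is regular. Step 2 excludes the case of one sign.

So a Lipschitz graph splits a small neighbourhood $W$ of $p$ into two domains $W^\pm$, on each of which $\kappa$ is Lipschitz. The set $E$ meets one of them, say $W^-$, and Theorem 3 on $W^-$ gives $W^-\subset E$. If the trace of $\kappa|_{W^+}$ were nonzero at some point of the graph, then $\kappa$ would have one sign near that point, contradicting Step 2. Hence $\kappa$ is Lipschitz in $W$, and Theorem 3 gives $W\subset E$. This is a contradiction. So $E=V\setminus\Sigma$, and Theorem 1 follows. ∎

**Proof of Corollary 2.** For Neumann-to-Dirichlet maps take $\mathcal C=\emptyset$.

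Suppose instead that the local Dirichlet-to-Neumann maps agree. Take the $\gamma_1$-solution in $H^1_0(\widetilde\Omega)$ with a source in $E_0$, and replace it inside $\Omega$ by the $\gamma_2$-harmonic function with the same trace. The result is the $\gamma_2$-solution with that source. So the Dirichlet Green functions agree on $E_0\times E_0$. If $n\ge3$, boundary determination [AG] gives $\sigma=\sigma_0$ on $\Gamma$, so $\gamma_1$ is locally Lipschitz. Apply Theorem 3 on $\widetilde\Omega$. ∎

## 4. Continuation of the mixed kernel

The rest of the paper proves Theorem 3. This section applies to all $n\ge2$.

### 4.1 Normalization and a first extension

Consider the largest open set on which $\gamma_1=\gamma_2$ a.e., and let $E$ be its component containing $E_0$. By unique continuation, $G_1=G_2$ on $E\times E$. If $E\ne V$, some ball in $E$ has a boundary point $p\in V\setminus E$. It suffices to prove that $\gamma_1=\gamma_2$ near $p$.

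Invert in that ball and apply a similarity. A Möbius change of variables preserves scalar conductivities, multiplying both by the same smooth positive factor, and it preserves Green kernels. So we may assume that $p=0$, that everything is defined near $\overline{B_{3R}}=\{|x|\le3R\}$ for a small $R$, and that the conductivities and kernels agree outside

$$Z=\{|x+e_1|\le1\}.$$

For $x\ne y$ define the joint solution

$$K(x,y)=G_1(x,y)\ \text{ if }y\notin Z,\qquad K(x,y)=G_2(x,y)\ \text{ if }x\notin Z.$$

**Proposition 6.** For some $\rho>0$, $K$ extends to a joint solution on $\{(x,y)\in B_\rho\times B_\rho:x\ne y\}$.

To begin, apply Lemma 5 with

$$X_+=B(\varepsilon e_1,\varepsilon),\quad X_*=B_\varepsilon,\quad X_-=B_{R/2},$$

$$Y_-=\{\tfrac34R<|y|<3R\},\quad Y_+=Y_-\setminus Z,\quad Y_*=\{R<|y|<2R\}.$$

By (P1) and (P2), $\theta_1+\theta_2>1$ for a small $\varepsilon$, which we fix. By unique continuation, the resulting function on $B_\varepsilon\times Y_*$ agrees with $K$ whenever $x\notin Z$ or $y\notin Z$. Do the same with the variables exchanged.

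Now $K$ is a joint solution on the set $\mathcal X$ of off-diagonal points of $B_{2R}\times B_{2R}$ that satisfy at least one of

$$x\notin Z;\qquad y\notin Z;\qquad|x|<\varepsilon,\ |y|>R;\qquad|y|<\varepsilon,\ |x|>R.$$

### 4.2 Negatively curved metrics

Put $\beta(x)=2x_1+\frac12|x|^2$. This function is convex, and $\beta\le-\frac12|x|^2$ on $Z$. For $\lambda\ge1$ consider the complete metric $g=e^{2\lambda\beta}dx^2$ on $\mathbb R^n$. Its sectional curvature on the plane spanned by Euclidean orthonormal vectors $e,e'$ is

$$-e^{-2\lambda\beta}\Big(2\lambda+\lambda^2\big(|\nabla\beta|^2-(\partial_e\beta)^2-(\partial_{e'}\beta)^2\big)\Big)<0.\tag{3}$$

So its distance function $d(x,y)$ is smooth off the diagonal, and $|\nabla_xd|_g=|\nabla_yd|_g=1$.

Identify the tangent spaces at $x$ and $y$ by parallel transport, and let $\perp$ denote the component normal to the connecting geodesic. Suppose that the curvature along this geodesic is at most $-k$, where $0<k\le d^{-2}$. Then the Hessian of $d$ on the product satisfies

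$$\operatorname{Hess}d\,[(\xi,\zeta)]\ge\frac{|\xi^\perp-\zeta^\perp|^2}{2d}+\frac{kd}8\big(|\xi^\perp|^2+|\zeta^\perp|^2\big).\tag{4}$$

Indeed, by the second variation formula the left side is at least $I=\int_0^d(|J'|^2+k|J|^2)$, where $J$ is the Jacobi field with end values $\xi^\perp,\zeta^\perp$. We have $I\ge|\xi^\perp-\zeta^\perp|^2/d$. At either end, $|J|^2\le\frac2d\int|J|^2+2d\int|J'|^2\le2I/(kd)$. These bounds give (4).

### 4.3 Extension across a level set of $d$

**Lemma 7.** Let $z_0=(x_0,y_0)\in B_{2R}\times B_{2R}$ and $d(z_0)=t>0$. A joint solution defined on $\{d>t\}$ near $z_0$ extends to a neighbourhood of $z_0$.

*Proof.* Use $g$-normal coordinates $\xi=(\xi_1,\xi')$ at $x_0$ and $\zeta$ at $y_0$, with first axes along $\nabla_xd$ and $\nabla_yd$. By (4) there is $a>0$ with

$$d-t\ge\xi_1+\zeta_1+4a(|\xi'|^2+|\zeta'|^2)-O(|\xi|^3+|\zeta|^3).$$

Put

$$\varphi(\xi)=\xi_1+3a|\xi'|^2-\tfrac a2\xi_1^2,\qquad\psi(\xi)=\varphi(\xi)-\tfrac a2|\xi|^2.$$

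For a small $r$ we then have

$$d-t>\varphi(\xi)+\varphi(\zeta)\quad\text{if }|\xi|,|\zeta|\le r\text{ and }(\xi,\zeta)\ne0.\tag{5}$$

At the origin $\nabla\psi=e_1$, and for every unit vector $e\perp e_1$,

$$\operatorname{Hess}\psi[e_1]+\operatorname{Hess}\psi[e]=3a>0.\tag{6}$$

For $0<s\ll r$ set

$$X_\pm=\{|\xi|<r,\ \varphi>\pm s\},\qquad O=\{|\xi|<r/2,\ -s+s^3<\varphi<s+s^3\}.$$

Let $\Sigma_+$ be the part of $\partial O$ where $\varphi=s+s^3$, and let $\Sigma_-$ be the closure of the rest. Then $\Sigma_\pm$ is a compact subset of $X_\pm$. On the top and bottom of $O$ we have $|\xi|\ge s/4$, and on its side $|\xi|=r/2$. So for small $s$ there is $\delta\in(0,s/2)$ with $\psi<\pm s-4\delta$ on $\Sigma_\pm$.

We claim that for all $\tau\ge0$ and all $\gamma_1$-harmonic $u$ on $X_-$,

$$\|e^{\tau\psi}u\|_O\le C\big(e^{\tau(s-3\delta)}\|u\|_{X_+}+e^{-\tau(s+3\delta)}\|u\|_{X_-}\big).\tag{7}$$

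*Case $n\ge3$.* Condition (6) is Hörmander's condition for the Carleman estimate

$$\tau^3\|e^{\tau\psi}v\|^2+\tau\|e^{\tau\psi}\nabla v\|^2\le C\|e^{\tau\psi}\Delta_gv\|^2.$$

It holds for large $\tau$ and $v\in H^2$ supported in $\{|\xi|<r\}$, if $r$ is small [Ho, Theorem 8.3.1]. The bounded first-order terms in the equation for $u$ can be absorbed. Apply the estimate to $\chi u$, where $\chi=1$ on $O$ and $\nabla\chi$ is supported very near $\partial O$. Caccioppoli's inequality then gives (7). For bounded $\tau$, (7) is trivial.

*Case $n=2$.* By (6) and conformality, $\psi$ is subharmonic near $x_0$. The sets $X_\pm$ are simply connected domains. Let $f=u+iv$, with $v$ vanishing at a fixed point of $X_+$. Then $\sup_{\Sigma_\pm}|f|\le C\|u\|_{X_\pm}$. Apply Lemma 4 with $h$ so close to the identity that $|\psi\circ h-\psi|\le\delta/2$ on $\overline O$. The maximum principle for $\log|F|+\tau\psi$ on $h(O)$ gives (7).

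Now let $X_*=\{|\xi|<r/2,\ \psi>-\delta\}$, which is contained in $O\cup X_+$. Taking $e^{2\tau s}=\|u\|_{X_-}/\|u\|_{X_+}$ in (7) shows that $(X_+,X_*,X_-)$ has exponent $\frac12+\frac\delta s$. Define $Y_\pm,Y_*$ in the same way. By (5), the cross in Lemma 5 has compact closure in $\{d>t\}$. We obtain a joint solution on $X_*\times Y_*$, which contains $z_0$.

The segment $\xi=\zeta=s'e_1$, $0<s'\le2s$, lies in $(X_*\times Y_*)\cap\{d>t\}$ and ends in $X_+\times Y_+$. Unique continuation along it shows that the new solution agrees with the given one on $\{d>t\}$ near $z_0$. ∎

### 4.4 Proof of Proposition 6

Work inside $B_{2R}\times B_{2R}$, and let $\mathcal Z$ be the complement of $\mathcal X$. Put $\eta_0=\varepsilon^2/16$ and $t_0=3e^{-2\lambda\eta_0}$.

If $x,y\in Z\setminus B_{\varepsilon/2}$, then $\beta\le-2\eta_0$ on the segment between them, so $d(x,y)<t_0$. Hence each point of $\mathcal Z\cap\{d\ge t_0\}$ has one coordinate in $B_{\varepsilon/2}$ and the other in $\overline{B_R}$. In particular this set is compact.

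For $t\ge t_0$, every component of $\mathcal X_t=\mathcal X\cup\{d>t\}$ meets $\mathcal X$. Otherwise it would be relatively compact and contain a local maximum of $d$, which is impossible. So an extension of $K$ to $\mathcal X_t$ is unique. An extension exists for large $t$. Let $t$ be the infimum of the values $\ge t_0$ for which one exists. By uniqueness, $K$ extends to $\mathcal X_t$.

Suppose $t>t_0$. At each $z_0\in\mathcal Z\cap\{d=t\}$, Lemma 7 gives a local extension on a product of small balls. We check that these extensions are compatible.

- Near $z_0$, $\mathcal X$ is a union of connected sets, each defined by requiring just one variable to lie outside a ball. After shrinking, each such set has $z_0$ in its closure. It then meets $\{d>t\}$, as one sees by moving the free variable. So the local extension agrees with $K$ on $\mathcal X$ too.
- Shrink all these neighbourhoods by a factor of three. If two of them now meet, the smaller lies in the triple of the larger. The two extensions agree on the part of the smaller one where $d>t$, hence on all of it.

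By compactness, $K$ extends to $\mathcal X_{t'}$ for some $t'<t$, a contradiction. So $K$ extends to $\mathcal X_{t_0}$.

Choose $\rho<R$ with $\beta>-\eta_0$ on $B_{2\rho}$. On $B_\rho\times B_\rho$ we have $d\ge e^{-\lambda\eta_0}|x-y|$. So $K$ extends to the connected set $\{x,y\in B_\rho:|x-y|>3e^{-\lambda\eta_0}\}$. These extensions are compatible by unique continuation. Let $\lambda\to\infty$. ∎

### 4.5 The transfer operator

Let $u$ be $\gamma_2$-harmonic on an open set $O\subset B_\rho$. For $x\in O$ choose $\chi\in C_c^\infty(O)$ equal to $1$ near $x$, and put

$$Tu(x)=\int\gamma_2(y)\big(u(y)\nabla_yK(x,y)-K(x,y)\nabla u(y)\big)\cdot\nabla\chi(y)\,dy.\tag{8}$$

By Green's identity this does not depend on $\chi$, so $T$ commutes with restriction to open subsets. The function $Tu$ is $\gamma_1$-harmonic, and $T$ is continuous under locally uniform convergence. Since $K=G_2$ for $x\notin Z$, we have $Tu=u$ on $O\setminus Z$. Unique continuation then gives $T1=1$ on $B_\rho$.

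## 5. End of the proof for $n=2$

We show that $T$ is the identity near $0$ by showing that it cannot create zeros. Put $B=B_\rho$. Let $\mu$ be the Beltrami coefficient of $\gamma_2$ on $B$, extended by zero, with $|\mu|\le k_0<1$.

**Lemma 8 (zero-free approximation).** Let $S\subset B$ be a union of two disjoint closed Jordan domains with piecewise smooth boundaries. Let $f_0$ be $\gamma_2$-holomorphic and zero-free near $S$. Then $f_0$ is a uniform limit on $S$ of zero-free $\gamma_2$-holomorphic functions on $B$.

*Proof.* Write $f_0=e^{g_0}$ near $S$, and fix $\delta>0$. Let $\mathcal M=\{\nu\in L^2(\mathbb C):|\nu|\le k_0\chi_B\}$, a closed convex set. For $\nu\in\mathcal M$, let $h$ be the principal map with $\bar\partial h=\nu\overline{\partial h}$, and put $q=\bar\partial h/\partial h$. Let $w$ be the solution from (Q1) of

$$(\bar\partial-q\partial)w=-\chi_S(\bar\partial-q\partial)g_0.$$

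By (Q1) and (Q2), the map $\nu\mapsto(h,w)\in C(\overline B)^2$ is continuous, and its image has compact closure $\mathcal K$. For every $(h,w)\in\mathcal K$, the map $h$ is the restriction of a principal map. Moreover, $(g_0+w)\circ h^{-1}$ is continuous on $h(S)$ and holomorphic in its interior.

Mergelyan's theorem gives a polynomial $H$ with

$$\sup_S|H\circ h-g_0-w|<\delta.\tag{9}$$

This condition is open in $(h,w)$ and convex in $H$. Using a finite partition of unity on $\mathcal K$, we may therefore choose $H$ of bounded degree and continuous in $(h,w)$. Adding a tiny fixed multiple of a higher power of $z$ makes every $H$ nonconstant. Define

$$\Theta(h,w)=\mu\,e^{-2i\operatorname{Im}H\circ h}\;\frac{\overline{H'\circ h}}{H'\circ h}\in\mathcal M.$$

The function $H'\circ h$ has finitely many zeros, so $\Theta:\mathcal K\to L^2$ is continuous by dominated convergence. Schauder's theorem gives $\nu$ with $\nu=\Theta(h,w)$. By the chain rule, the zero-free function $f_\delta=e^{H\circ h}$ then solves $\bar\partial f_\delta=\mu\overline{\partial f_\delta}$.

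Let $\delta\to0$. Along a subsequence, the functions $w=w_\delta$ converge uniformly on $\mathbb C$ to some $w_0\in W^{1,p}_{\rm loc}$ that vanishes at infinity. By (9), $f_\delta\to e^{g_0+w_0}$ uniformly on $S$. So both $g_0$ and $g_0+w_0$ solve $\bar\partial g=\mu e^{-2i\operatorname{Im}g}\overline{\partial g}$ in the interior of $S$. Outside $S$, $w_0$ is a limit of quasiregular maps that are holomorphic off $\overline B$. Subtracting the two equations on $S$, we get

$$|\bar\partial w_0|\le k_0\chi_B|\partial w_0|+2\chi_S|\partial g_0|\,|w_0|\quad\text{a.e. in }\mathbb C.$$

By (Q3) and Liouville's theorem, $w_0=0$. ∎

For a $\gamma_2$-holomorphic $f$ on $B$, let $Tf$ be the $\gamma_1$-holomorphic function with real part $T(\operatorname{Re}f)$ that equals $f$ on the connected set $B\setminus Z$. This map is real-linear and fixes constants. By §4.5 and §2.1 it has the following property.

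$(*)$ If $f_j\to f$ locally uniformly on a domain $O\subset B$ that meets $B\setminus Z$, then $Tf_j\to Tf$ locally uniformly on $O$.

**Claim.** If $f$ is nonconstant, $z_0\in B_{\rho/4}$ and $f(z_0)\ne0$, then $Tf(z_0)\ne0$.

*Proof.* The zeros of $f$ are isolated. So there is a closed rectangle $P\subset B_{\rho/4}$, free of zeros of $f$, whose interior contains $z_0$ and a point outside $Z$. Let

$$Q=\{\rho/4\le|z|\le3\rho/4,\ \operatorname{Re}z\le\rho/8\}.$$

Lemma 8 gives zero-free $\gamma_2$-holomorphic functions $f_j$ on $B$ with $f_j\to f$ on $P$ and $f_j\to1$ on $Q$.

Consider the circle $|z|=\rho/2$. Its intersection with $Z$ is a compact subset of the interior of $Q$, and there $Tf_j\to1$ by $(*)$. On the rest of the circle, $Tf_j=f_j$. So $|Tf_j-f_j|<|f_j|$ on the whole circle for large $j$. Thus $Tf_j$ has the same winding number as $f_j$, namely zero. By (Q2), $Tf_j$ has no zeros in $B_{\rho/2}$.

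By $(*)$ again, $Tf_j\to Tf$ near $z_0$. The map $Tf$ is nonconstant, so a zero at $z_0$ would have positive index. That would force zeros of $Tf_j$ for large $j$. ∎

Fix a nonconstant $\gamma_2$-holomorphic $f$ on $B$, and apply the Claim to $f-Tf(z_0)$. This gives $Tf(z_0)=f(z_0)$ for every $z_0\in B_{\rho/4}$. So $f$ solves both Beltrami equations in $B_{\rho/4}$. Since $\partial f\ne0$ a.e., $\gamma_1=\gamma_2$ there. This proves Theorem 3 for $n=2$. ∎

## 6. End of the proof for $n\ge3$

With $b_j=\nabla\log\gamma_j\in L^\infty$, the kernel satisfies

$$\Delta_xK+b_1(x)\cdot\nabla_xK=0,\qquad\Delta_yK+b_2(y)\cdot\nabla_yK=0\qquad(x\ne y).\tag{10}$$

The sum of these equations is elliptic. So $K\in H^2_{\rm loc}\cap C^1$ off the diagonal, with the usual interior estimates. We first show that the singularity of $K$ has finite order, and then identify it.

### 6.1 A weighted estimate

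In this subsection all norms, derivatives and volumes refer to the metric $g$ of §4.2. Let $\lambda$ be large, $x,y\in B_\rho$ and $|x-y|\le\lambda^{-2}$. Put $k=\lambda e^{-2\lambda\beta(y)}$.

The factor $e^{\lambda\beta}$ varies by a factor $1+O(1/\lambda)$ on $B(x,3\lambda^{-2})$. So the geodesic from $x$ to $y$ stays in this ball, and

$$d=(1+O(1/\lambda))\,e^{\lambda\beta(x)}|x-y|,\qquad kd^2\le2\lambda^{-3}.\tag{11}$$

By (3), the curvature along the geodesic lies in $[-C\lambda k,-k]$. Write $\Box=\Delta_{g,x}-\Delta_{g,y}$. Hessian comparison gives

$$0\le\operatorname{Hess}_xd\le C/d,\qquad|\Box d|\le C\lambda kd,\tag{12}$$

because both Laplacians of $d$ equal $(n-1)/d+O(\lambda kd)$.

**Lemma 9.** There are constants $N,\lambda_0,C$ with the following property. Let $\lambda\ge\lambda_0$ and $c>0$, and put $w=(d-c)_+^N$ and $\omega=wd$. Let $u$ be $H^2_{\rm loc}$ off the diagonal, with compact support in $\{x,y\in B_\rho:|x-y|\le\lambda^{-2}\}$. Then

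$$\int\omega\big(k|\nabla u|^2+\lambda^3k^2u^2\big)\le C\int\omega\big(|\Delta_{g,x}u|^2+|\Delta_{g,y}u|^2\big).\tag{13}$$

*Proof.* **Normal derivatives.** Put $\widetilde\nabla u=(\nabla_xu,-\nabla_yu)$, $X=\widetilde\nabla d$ and $\mathcal L=|\nabla_xu|^2-|\nabla_yu|^2$. Since $Xd=0$,

$$\operatorname{div}\Big(w\big[(Xu)\widetilde\nabla u-\tfrac12\mathcal LX\big]\Big)=w(Xu)\Box u+w'(Xu)^2+w\operatorname{Hess}d\,[\widetilde\nabla u]-\tfrac12w\mathcal L\,\Box d.$$

Let $H=\nabla_xu+\nabla_yu$, using parallel transport. Then $|H|^2=(Xu)^2+|H^\perp|^2$ and $|\mathcal L|\le2|H||\nabla u|$. Also $w'\ge Nw/d\ge2w/d$. Integrate the identity and use (4) and (12):

$$\int w\Big(\frac{2(Xu)^2}d+\frac{|H^\perp|^2}{2d}+\frac{kd}8|\nabla^\perp u|^2\Big)\le\int w\big(|Xu||\Box u|+C\lambda kd\,|H||\nabla u|\big).$$

Here $|\nabla^\perp u|^2=|\nabla_x^\perp u|^2+|\nabla_y^\perp u|^2$. By Young's inequality and $\lambda^2kd^2\le2/\lambda$,

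$$\int\omega k|\nabla^\perp u|^2\le C\int\omega|\Box u|^2+\frac C\lambda\int\omega k|\nabla u|^2.\tag{14}$$

**Derivatives along the geodesic.** Fix $y$. Let $\nu=\nabla_xd$ and $W(d)=\int_0^d\omega$, so that $W\le\omega d/N$. By (12),

$$\operatorname{div}_x\Big(W\big[u_\nu\nabla_xu-\tfrac12|\nabla_xu|^2\nu\big]\Big)=Wu_\nu\Delta_{g,x}u+\tfrac12\omega\big(u_\nu^2-|\nabla_x^\perp u|^2\big)+O\big(\tfrac Wd|\nabla_xu|^2\big).$$

Integrate in $x$, and fix $N$ large enough to absorb the error terms. This gives

$$\int\omega|\nabla_xu|^2\le C\int\omega\big(|\nabla_x^\perp u|^2+d^2|\Delta_{g,x}u|^2\big).$$

Multiply by $k$ and integrate in $y$. The same estimate holds with $x$ and $y$ exchanged, because $k$ is comparable to $\lambda e^{-2\lambda\beta(x)}$. Together with (14) and (11), this bounds the gradient term in (13) for large $\lambda$.

**The zeroth-order term.** Integrate $\operatorname{div}_x(Wu^2\nu)$ in $x$ and use $\Delta_{g,x}d\ge0$. This gives $\int\omega u^2\le2\int W|uu_\nu|$, hence $\int\omega u^2\le\int\omega d^2|\nabla_xu|^2$. Multiply by $\lambda^3k^2$, integrate in $y$, and use (11). ∎

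### 6.2 The singularity has finite order

**Lemma 10.** There is $A$ such that $|K(x,y)|\le C|x-y|^{-A}$ near $(0,0)$.

*Proof.* Put $\eta=\rho^2/200$. If $|x|\ge\rho/8$ and $\beta(x)\ge-\eta$, then $x\notin Z$. At such points $K=G_2$, so

$$|K|+|\nabla K|\le C|x-y|^{1-n}.\tag{15}$$

Define the finite quantity

$$M(t,\delta)=1+\sup\{|K(x,y)|:|x|\le\rho/2,\ \beta(x)\ge t,\ \delta\le|x-y|\le\rho/4\},$$

with $\sup\emptyset=0$. We claim that for large $\lambda$ and $-\eta\le t<t+s\le0$,

$$M(t+s,16e^{-\lambda s})\le e^{C\lambda}M(t,\lambda^{-2}/4),\tag{16}$$

where $C$ and the threshold for $\lambda$ do not depend on $t$ or $s$.

Let $\chi=\chi_0(x)\chi_1(\lambda^2(x-y))$. Here $\chi_0\in C_c^\infty(B_{\rho/3})$ equals $1$ on $B_{\rho/4}$, and $\chi_1\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. Apply Lemma 9 with $c=e^{\lambda t}$ and

$$u=e^{-\frac{n-2}2\lambda(\beta(x)+\beta(y))}\chi K.$$

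The conformal transformation law reads

$$\Delta_g\big(e^{-\frac{n-2}2\lambda\beta}v\big)=e^{-\frac{n+2}2\lambda\beta}\big(\Delta v+O(\lambda^2)v\big).$$

With (10) it gives

$$|\Delta_{g,x}u|^2+|\Delta_{g,y}u|^2\le\frac C\lambda\big(k|\nabla u|_g^2+\lambda^3k^2u^2\big)+e^{C\lambda}(K^2+|\nabla K|^2)\,1_{\operatorname{supp}\nabla\chi}.$$

The first term on the right is absorbed in (13).

On $\operatorname{supp}\chi\cap\{\omega\ne0\}$, (11) shows that $\beta(x)\ge t+1/\lambda$ and $|x-y|\ge e^{-C\lambda}$. Where $\chi_0$ is differentiated, we use (15). Where $\chi_1$ is differentiated, we use interior estimates on balls of radius $\lambda^{-2}/8$. All remaining factors are at most $e^{C\lambda}$, so

$$\int\omega\,|\chi K|^2\,dx\,dy\le e^{C\lambda}M(t,\lambda^{-2}/4)^2.\tag{17}$$

Now take a point $(x,y)$ occurring in the supremum on the left of (16). If $|x|\ge\rho/8$, use (15). If $|x-y|\ge\lambda^{-2}/4$, use the definition of $M$. Otherwise, on the ball of radius $|x-y|/4$ about $(x,y)$ we have $\chi=1$ and $d\ge2e^{\lambda t}$, so $\omega\ge e^{-C\lambda}$. Then (17) and the local $L^2$-to-$L^\infty$ estimate bound $K(x,y)$. This proves (16).

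Take $\lambda_j=2^j\lambda_*$ and $s_j=\lambda_j^{-1/2}$. Choose $\lambda_*$ so large that $\sum s_j<\eta/3$ and $16e^{-\lambda_js_j}\le\lambda_{j+1}^{-2}/4$ for all $j$. Iterating (16) from $t=-\eta$ gives

$$M(-2\eta/3,\lambda_j^{-2}/4)\le Ce^{C\lambda_j}.$$

One more application, with $s=\eta/3$, gives

$$M(-\eta/3,16e^{-\lambda_j\eta/3})\le Ce^{C\lambda_j}.$$

Since $\lambda_{j+1}=2\lambda_j$, it follows that $M(-\eta/3,\delta)\le C\delta^{-A}$ for small $\delta$. ∎

### 6.3 The leading singularity

Let $\Phi$ be the fundamental solution of $-\Delta$. We use a standard fact. If $b>0$ is not an integer and $|F(v)|\le|v|^{-b-2}$ on a punctured ball, then $\Delta u=F$ has a solution there with $|u|\le C|v|^{-b}$. To construct it, integrate $-F(v')$ against $\Phi(v-v')$. If $b>n-2$, first subtract from this kernel its Taylor polynomial in $v'$ of degree $\lfloor b+2-n\rfloor$.

Suppose that $|K|\le C|x-y|^{-A}$ near $(0,0)$, with an integer $A\ge n-2$. Then $|\nabla K|\le C|x-y|^{-A-1}$, and by (10) the same bound holds for $\Delta_yK$. Apply the fact with $b=A-\frac12$, and expand the harmonic remainder in spherical harmonics. Uniformly for $x$ near $0$,

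$$K(x,x+v)=P(x,v)+O(|v|^{-A+1/2}),\tag{18}$$

where $P(x,\cdot)$ is harmonic off $0$ and homogeneous of degree $-A$. So $K_\epsilon(x,v)=\epsilon^AK(x,x+\epsilon v)$ tends to $P$ locally uniformly for $v\ne0$, and $P$ is continuous.

Subtracting the two equations (10) gives

$$\big(2\nabla_x+b_1(x)+b_2(x+\epsilon v)\big)\cdot\nabla_vK_\epsilon=\epsilon\Delta_xK_\epsilon+b_1(x)\cdot\epsilon\nabla_xK_\epsilon.$$

The fields $\nabla_vK_\epsilon$ and $\epsilon\nabla_xK_\epsilon$ are locally bounded, so they converge weak-$*$ to $\nabla_vP$ and $0$. Also $b_2(x+\epsilon v)\to b_2(x)$ in $L^1_{\rm loc}$. Passing to the limit in distributions, we obtain

$$\nabla_x\cdot\nabla_v\big(\sqrt{\gamma_1(x)\gamma_2(x)}\,P\big)=0.$$

Write $\sqrt{\gamma_1\gamma_2}\,P=p(x,\partial_v)\Phi$, where $p(x,\cdot)$ is a homogeneous harmonic polynomial of degree $A-n+2$. If a polynomial $q$ satisfies $q(\partial)\Phi=0$ off the origin, then $q(\zeta)$ is divisible by $\zeta\cdot\zeta$. Therefore

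$$\zeta\cdot\nabla_xp(x,\zeta)=0\qquad\text{for all }\zeta\in\mathbb C^n\text{ with }\zeta\cdot\zeta=0.\tag{19}$$

**Lowering the order.** Suppose $A>n-2$. For $x\notin Z$ we have $K=G_2=O(|x-y|^{2-n})$, so $p(x,\cdot)=0$. For a null vector $\zeta\ne0$, (19) says that $p(\cdot,\zeta)$ is holomorphic on each plane parallel to $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$.

Since $Z$ is a ball with $0\in\partial Z$, every planar disc of a fixed radius centred close enough to $0$ meets the complement of $Z$. So $p(x,\zeta)=0$ for all $x$ near $0$ and all null $\zeta$. A harmonic polynomial that vanishes on the null cone is zero. Thus $P=0$ for $x$ near $0$.

By (18), $K=O(|x-y|^{-A+1/2})$ near $(0,0)$. Repeating the decomposition with $b=A-\frac32$ gives $K=O(|x-y|^{-A+1})$. Starting from Lemma 10, we reach $A=n-2$ after finitely many steps.

**Conclusion.** For $A=n-2$, the polynomial $p(x,\cdot)$ has degree zero. Null vectors span $\mathbb C^n$, so (19) shows that $p$ is a constant $c$. Thus $P=c(\gamma_1\gamma_2)^{-1/2}\Phi$.

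In (8) take $u=1$ and $\chi(y)=\chi_1((y-x)/\epsilon)$, and let $\epsilon\to0$. For $x$ near $0$ this gives

$$1=T1(x)=\gamma_2(x)\int\nabla_vP(x,v)\cdot\nabla\chi_1(v)\,dv=c\sqrt{\gamma_2(x)/\gamma_1(x)}.$$

Points outside $Z$ show that $c=1$. Hence $\gamma_1=\gamma_2$ near $0$. This completes the proof of Theorem 3, and with it the proofs of Theorem 1 and Corollary 2. ∎
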